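\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bB{\mathbb B}\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bN{\mathbb N}
\def\bR{\mathbb R}\def\bT{\mathbb T}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\fA{\mathfrak A}\def\fU{\mathfrak U}\def\fc{\mathfrak c}\def\fl{\mathfrak l}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fr{\mathfrak r}\def\fw{\mathfrak w}
\def\fx{\mathfrak x}\def\fy{\mathfrak y}
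\def\al{\alpha}\def\la{\lambda}\def\ph{\varphi}\def\eps{\varepsilon}
\def\lan{\langle}\def\ran{\rangle}\def\de{\partial}\def\inv{^{-1}}
\def\End{\operatorname{End}}\def\dist{\operatorname{dist}}\def\tr{\operatorname{tr}}
\def\HS{{\rm HS}}\def\fin{{\rm fin}}

\begin{document}

\title[A noncommutative Schwarz theorem]
{Invariant Schwartz functions\\ on nilpotent Lie groups:\\ a noncommutative Schwarz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact group of automorphisms of a nilpotent Lie group $N$. When the algebra $\bD(N)^K$ of invariant differential operators is commutative, Fischer, Ricci and Yakimova conjectured that the $K$-invariant Schwartz functions on $N$ correspond exactly to the Schwartz functions of its generators.

We prove a theorem of this kind for every pair $(N,K)$, with no commutativity assumption and no bound on the step of $N$. The elements of $\cS(N)^K$ are exactly the smooth functions, flat at infinity, of finitely many noncommuting invariant operators. The conjecture is the commutative case. The main new ingredient is a quantitative Schur lemma: for any compact linear group, the invariants of the Weyl algebra act on the multiplicity spaces of the Fock representation with an inverse polynomial spectral gap.
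\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper $N$ is a nilpotent Lie group, connected and simply connected, and $K$ is a compact subgroup of ${\rm Aut}(N)$. Two algebras are attached to these data:
\begin{enumerate}
\item[(i)] the finitely generated algebra $\bD(N)^K$ of differential operators commuting with left translations and with $K$;
\item[(ii)] the convolution algebra $\cS(N)^K$ of $K$-invariant Schwartz functions.
\end{enumerate}
We ask whether the second can be obtained from the first by functional calculus.

If these algebras are commutative, $(N,K)$ is called a {\it nilpotent Gelfand pair}, and the question has a well-known formulation. Fix formally self-adjoint generators $\cD=(D_1,\dots,D_d)$ of $\bD(N)^K$. Their eigenvalues on the bounded spherical functions $\ph$ fill a closed set $\Sigma_\cD\subset\bR^d$, and the spherical transform $\cG F(\ph)=\int_NF(x)\ph(x\inv)\,dx$ becomes a function on $\Sigma_\cD$. Write $\cS(\Sigma_\cD)$ for the quotient of $\cS(\bR^d)$ by the functions vanishing on $\Sigma_\cD$. The following was conjectured in \cite{FR,FRY1}:
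\begin{equation*}
\text{\it $\cG$ is an isomorphism from $\cS(N)^K$ to $\cS(\Sigma_\cD)$.}\tag{S}
\end{equation*}
One half of it follows from Hulanicki's functional calculus \cite{Hu}.

\begin{theorem}[\cite{ADR2,FR}]\label{known}
For every nilpotent Gelfand pair, $\cG\inv$ maps $\cS(\Sigma_\cD)$ continuously into $\cS(N)^K$.
\end{theorem}

For abelian $N$, the other half amounts to the theorem of G.~Schwarz \cite{Schw} that smooth invariants of a compact group are smooth functions of its polynomial invariants. It was proved for Heisenberg groups by Astengo, Di Blasio and Ricci \cite{ADR1,ADR2}, for rank-one actions on the centre in \cite{FR,FRY1}, and under Vinberg's condition by Fischer, Ricci and Yakimova \cite{FRY3}, whose inductive scheme is developed further in \cite{FRY4}. See \cite{ADR3} for Gelfand pairs of polynomial growth.

Commutativity is a severe restriction. It forces $N$ to have step at most two \cite{BJR}, and on a Heisenberg group it forces $K$ to act without multiplicities on the Fock space. We show that it can be dropped altogether.

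\medskip

We need a substitute for the coordinates on $\Sigma_\cD$, and a notion of smooth function of noncommuting variables. Take a basis $\{X_i\}$ of $\fn={\rm Lie}(N)$, orthonormal for a $K$-invariant inner product, and set
$$
L=1-\sum_iX_i^2\ ,\qquad R=L\inv\ .
$$
If $D\in\bD(N)^K$ has order at most $2k$, then $DR^k$ is bounded on $L^2(N)$. We call these operators the {\it invariant Riesz transforms}. The $*$-algebra they generate is finitely generated (Lemma \ref{riesz}), and we fix self-adjoint generators $A=(A_1,\dots,A_q)$ of norm at most $1/4$. They should be viewed as coordinates on a compactified spectrum, with $R$ vanishing at infinity.

For a polynomial $p$ in noncommuting variables $x_1,\dots,x_q$, let $\|p\|$ be the supremum of $\|p(T_1,\dots,T_q)\|$ over all tuples of self-adjoint contractions on Hilbert spaces. In the completion for this norm, let $C^\infty\lan x\ran$ be the set of sums
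$$
g=\sum_np_n\ ,\qquad \deg p_n\le n\ ,\qquad \|p_n\|=O(n^{-s})\text{ for every }s\ .
$$
With commuting variables, this would be the classical description of $C^\infty([-1,1]^q)$ by polynomial approximation.

\begin{theorem}\label{main}
Let $(N,K)$ be arbitrary. A bounded operator on $L^2(N)$ is the convolution with a function in $\cS(N)^K$ if and only if, for every $k\in\bN$, it has the form
$$
R^kg_k(A_1,\dots,A_q)\ ,\qquad g_k\in C^\infty\lan x\ran\ .
$$
\end{theorem}

The difficult implication does not depend on this particular notion of smoothness. We prove it for all smooth subalgebras of the following kind, cf. Blackadar and Cuntz \cite{BC} and Kissin and Shulman \cite{KS}.

\begin{definition}
A {\rm differential algebra} is a unital $*$-subalgebra $\cC$ of a $C^*$-algebra, complete for a sequence of $*$-invariant norms $\|\ \|\le\|\ \|_{(1)}\le\|\ \|_{(2)}\le\cdots$ which satisfy
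\begin{equation}\label{leibniz}
\|ab\|_{(p)}\le\kappa_p\big(\|a\|_{(p)}\|b\|+\|a\|\,\|b\|_{(p)}\big)\ .
\end{equation}
\end{definition}

\begin{theorem}\label{envelope}
Let $\cC$ be a differential algebra and $\vartheta:\cC\to\cL(L^2(N))$ a unital $*$-homomorphism, contractive for the $C^*$-norms. If $\vartheta(\cC)$ contains the invariant Riesz transforms, then it contains $\cS(N)^K$.
\end{theorem}

The inclusion is continuous by the closed graph theorem. Two choices of $\cC$ give the following consequences.

\begin{corollary}\label{commutators}
For every pair $(N,K)$ there is a Schwartz norm $\|\ \|_\cS$ such that
$$
\big\|[T,\pi(F)]\big\|\le\|F\|_\cS\,\max_j\big\|[T,\pi(A_j)]\big\|
$$
for all $F\in\cS(N)^K$, all unitary representations $\pi$ of $N$ and all bounded operators $T$ on the space of $\pi$.
\end{corollary}

\begin{corollary}\label{propertyS}
Every nilpotent Gelfand pair has Property {\rm(S)}.
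\end{corollary}

No classification is used. Schwarz's theorem enters the proof as a tool, so that we do not obtain a new proof of it.

\medskip

We now describe the proof. The obstacle which has no counterpart for Gelfand pairs already appears on the Heisenberg group. The multiplicity spaces of $K$ in the Fock representation, which are lines for a Gelfand pair, can have unbounded dimension. The invariant differential operators act irreducibly on them, but this is not enough: subspaces invariant up to exponentially small errors would be incompatible with Corollary \ref{commutators}.

Section \ref{sec-weyl} excludes such subspaces, with polynomial bounds, for every compact linear group (Theorem \ref{gap}). The idea is that the tensor squares of the reproducing kernels of a multiplicity space span the kernel of a positive operator built from invariants of bounded degree. A division theorem of H\"ormander gives this operator a spectral gap. It follows that an almost invariant projection almost fixes, or almost kills, each reproducing kernel. These kernels form a connected set, so the alternative is the same for all of them.

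The passage to a general $N$ occupies Sections \ref{sec-families}--\ref{sec-conclusion}. From \cite{ADR2,FRY3} we take the strategy of combining a Taylor development on a singular set with a simpler problem on its complement. We apply it to families of twisted group algebras, similar to the variable groups of \cite{LL}. These are simplified by central Fourier transforms and by Kirillov's reduction \cite{Ki} until only Weyl algebras remain.

\section{Generalities}\label{sec-general}

\subsection{Invariant Riesz transforms}

Through $D\mapsto D\delta$ we regard differential operators as elements of the convolution algebra $\fU$ of distributions supported at the identity. Distributions act on $L^2(N)$ by left convolution. These conventions only reverse the order of products. Let $|x|$ be the Riemannian distance of $x\in N$ from the identity.

We use the following standard consequences of ellipticity and of heat kernel estimates \cite{Ne,VSC}. The kernel of a Riesz transform agrees with a Schwartz function outside any neighbourhood of the identity. Given $p$, if $k$ is large, the left-invariant derivatives of order at most $p$ of the kernel of $R^k$ belong to $L^2\big((1+|x|)^p\,dx\big)$.

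\begin{lemma}\label{riesz}
The invariant Riesz transforms generate a finitely generated algebra.
\end{lemma}

\begin{proof}
By Hilbert's theorem, ${\rm gr}\,\fU^K$ is generated in degrees at most some $k_0$. We show, by induction on the order $m$ of $D$, that $DR^k$ is a polynomial in the Riesz transforms with $k\le k_0$. This is clear if $m\le2k_0$.

Otherwise, up to terms of lower order, $D$ is a sum of products $D'D''$, where $D'$ has even order $2k'$ with $0<k'\le k_0$, and $D''$ has order $m-2k'$. Then
$$
D'D''R^k=D'R^{k'}\big(D''R^{k-k'}+[L^{k'},D'']R^k\big)\ ,
$$
and both $D''$ and $[L^{k'},D'']$ have order less than $m$.
\end{proof}

Let $\cA$ be the $C^*$-algebra generated by $1$ and the $A_j$. The $A_j$ preserve $\cS(N)$ and commute with right translations, so $\cA$ consists of multipliers of $C^*(N)$. Hence each unitary representation $\pi$ of $N$ defines a representation of $\cA$, with $\pi(DR^k)=d\pi(D)d\pi(L)^{-k}$.

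\subsection{Functional calculus in differential algebras}

\begin{lemma}\label{calculus}
Let $\cC$ be a differential algebra. There are exponents $c_p$ with the following properties.
\begin{enumerate}
\item[\rm(i)] If $\|a_i\|\le1$, then $\|a_1\cdots a_\ell\|_{(p)}\le(2\ell)^{c_p}\max_i\|a_i\|_{(p)}$.
\item[\rm(ii)] Let $a$ be a smooth map from a manifold to the self-adjoint part of $\cC$, and let $\psi\in\cS(\bR)$ or $\psi(t)=e^{it}$. Then $\psi(a)$ is a smooth map into $\cC$, and
$$
\max_{|\al|\le p}\|\de^\al\psi(a)\|_{(p)}\le C\Big(1+\max_{|\al|\le p}\|\de^\al a\|_{(p)}\Big)^{c_p}\ .
$$
Here $\de^\al$ denotes a product of $|\al|$ vector fields from a given finite set. For $\psi\in\cS(\bR)$, the constant $C$ is bounded by a Schwartz norm of $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), split the product into halves repeatedly and use \eqref{leibniz}. Applying (i) to $e^{ia}=(e^{ia/\ell})^\ell$, with $\ell\approx1+\|a\|_{(p)}$, bounds $\|e^{ia}\|_{(p)}$ polynomially. Derivatives are estimated by Duhamel's formula, and general $\psi$ by Fourier inversion.
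\end{proof}

Suppose that a $C^*$-algebra has an increasing sequence of self-adjoint subspaces $\fA_n\ni1$ with $\fA_m\fA_n\subset\fA_{m+n}$. The elements for which all norms
\begin{equation}\label{jackson}
\|a\|_{(p)}=\|a\|+\sup_{n\ge1}n^p\dist(a,\fA_n)
\end{equation}
are finite form a differential algebra, because
$$
\dist(ab,\fA_{2n})\le\dist(a,\fA_n)\|b\|+2\|a\|\dist(b,\fA_n)\ .
$$
The algebra $C^\infty\lan x\ran$ is of this form.

\subsection{Operators with rapidly decreasing kernels}\label{sec-M}

Now let $\fA_n$ be the space of bounded convolution operators with kernel supported in $\{|x|\le n\}$. Denote by $\cM$ the differential algebra of those $T\in\cA$ for which the norms \eqref{jackson} are finite. It contains the Riesz transforms.

\begin{lemma}\label{easy}
\begin{enumerate}
\item[\rm(i)] $\cM$ acts continuously on $\cS(N)$.
\item[\rm(ii)] If $T=R^kT_k$ with $T_k\in\cM$ for every $k$, then $T\in\cS(N)^K$. Each Schwartz norm of $T$ is bounded by a constant times $\|T_k\|_{(p)}$, for suitable $k,p$.
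\item[\rm(iii)] $g(A)\in\cM$ for every $g\in C^\infty\lan x\ran$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decomposing $N$ into annuli of thickness $n$, one sees that $T\in\fA_n$ has norm $O(n^s\|T\|)$ on $L^2\big((1+|x|)^s\,dx\big)$. So the elements of $\cM$ are bounded on all these spaces. They commute with left-invariant vector fields, and (i) follows. The kernel of $T^*$ in (ii) is obtained by applying $T_k^*$ to the kernel of $R^k$, and this gives (ii).

Let $p$ be a polynomial of degree $n$. Bernstein's inequality along lines gives
$$
\|p(A)-p(A')\|\le2n\|p\|\max_j\|A_j-A'_j\|
$$
for self-adjoint tuples of norm at most $1/2$. For $s$ large, choose $A'_j\in\fA_s$ with $\|A_j-A'_j\|=O(s^{-m})$. Then $p(A')\in\fA_{ns}$, so that $\|p(A)\|_{(m)}\le C_mn^{m+1}\|p\|$. This proves (iii).
\end{proof}

In proving Theorem \ref{envelope} we may replace $\cC$ by $\vartheta\inv(\cM)$, with the norms $\|a\|_{(p)}+\|\vartheta a\|_{(p)}$. {\it From now on $\vartheta$ is a continuous map of $\cC$ into $\cM$}, and we write $\pi(a)$ for $\pi(\vartheta a)$.

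Fix a self-adjoint $r\in\cC$ with $\vartheta r=R$. For $\phi\in\cS(\bR)$, let $\phi[L]\in\cC$ be the value at $r$ of the smooth function $t\mapsto\phi(1/t)$. Then $\vartheta\phi[L]=\phi(L)$. By Lemmas \ref{calculus} and \ref{easy}, both $\phi[L]\in\cC$ and $\phi(L)\in\cS(N)^K$ depend continuously on $\phi$.

We also fix a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set $\chi_n(t)=\chi(2^{-n}t)$. For $n\ge1$, let $\psi_n$ be equal to $\chi_{n-1}-\chi_{n-2}$ for $t>0$, and to $0$ otherwise. Then $\sum\psi_n=1$ on $[1,\infty)$ and $\chi_n\psi_n=\psi_n$.

\section{Invariants of the Weyl algebra}\label{sec-weyl}

In this section $H$ is any compact Lie group, acting unitarily on a finite-dimensional space $V$. Let $\cF=\bigoplus\cF_n$ be the space of holomorphic polynomials on $V$, graded by degree, with the Gaussian inner product.

The Weyl algebra $\cW$ consists of the differential operators with polynomial coefficients. It is a $*$-algebra, filtered by the total degree in $z$ and $\de_z$. Let $\cW_e$ be the subspace mapping each $\cF_n$ into $\cF_{n+e}$. By Hilbert's theorem, $\cW^H$ is finitely generated, and $(\cW\otimes\sigma)^H$ is a finitely generated right $\cW^H$-module for each finite-dimensional $H$-module $\sigma$. Every linear map $\cF_{\le n}\to\cF$ is the restriction of an element of $\cW$.

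When $n$ is the degree under consideration, $a\preceq b$ means that $a\le C(2+n)^Cb$, with $C$ independent of $n$.

\subsection{Division estimates}

We use the following case of \cite[Th.~7.6.11]{Ho}. Let $Q$ be a matrix of polynomials on $\bC^d$ and $\phi$ a Lipschitz plurisubharmonic function. There are $s$ and $C$ such that, if $F=QG_0$ with $G_0$ entire, then $F=QG$ for an entire $G$ with
\begin{equation}\label{hormander}
\int|G|^2e^{-\phi}(1+|z|^2)^{-s}\le C\int|F|^2e^{-\phi}\ .
\end{equation}
The next lemma is a version, with polynomial loss, of Shalit's stable division \cite{Sh}. H\"ormander's theorem is used for a related division in the Fock space by Bruce and Dor-On \cite{BD}.

\begin{lemma}\label{division}
Let $q_1,\dots,q_r\in\bC[z]^p$, and let $\bB$ be the unit ball of a norm on $\bC^d$. Each $f$ of degree at most $n$ in the module generated by the $q_i$ can be written as $\sum q_ig_i$, with polynomials $g_i$ satisfying $\sup_\bB|g_i|\preceq\sup_\bB|f|$.
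\end{lemma}

\begin{proof}
The homogenisations $F(z,t)=t^nf(z/t)$ of all such $f$, for all $n$, span a graded submodule of $\bC[z,t]^p$. Choose homogeneous generators $Q_k$ of it, and put $\|(z,t)\|=\max(\|z\|,|t|)$. The supremum of $|F|$ on the unit ball of this norm is $\sup_\bB|f|$, by the maximum principle.

Apply \eqref{hormander} with $\phi=2\|(z,t)\|$. The weights are invariant under the circle, so we may replace $G_k$ by its homogeneous component of degree $n-\deg Q_k$.

For a homogeneous polynomial $G$ of degree $m$, both weighted integrals are comparable, up to powers of $2+m$, with $4^{-m}(2m)!\,\sup|G|^2$, the supremum being taken on the unit ball. This follows from polar coordinates, since $|G|$ exceeds half of that supremum on a ball of radius $c/(1+m)$. Hence $\sup|G_k|\preceq\sup|F|$. Finally set $t=1$, and express the $Q_k(z,1)$ in terms of the $q_i$.
\end{proof}

Let $G=H^0\times Z$, where $H^0$ is the identity component of $H$ and $Z$ is a torus acting unitarily on $V$, commuting with $H$ and containing the scalars. Fix a maximal torus and positive roots, with corresponding unipotent group $U^+\subset G_\bC$. The highest weight vectors in $\cF$ span a finitely generated domain \cite{Gr},
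$$
\cR=\cF^{U^+}=\bigoplus_\mu\cR_\mu\ .
$$
Each weight space $\cR_\mu$ lies in a single $\cF_n$, and it is the multiplicity space of the $G$-type $\mu$. For $s\in\cR$ we write $m(s)$ for multiplication by $s$ on $\cR$. Its adjoint $m(s)^*$ is always taken in $\cR$.

\begin{lemma}\label{division-R}
Let $q_i\in(\cR_{\al_i})^p$, $1\le i\le r$. The nonzero singular values of
$$
\bigoplus_i\cR_{\mu-\al_i}\longrightarrow(\cR_\mu)^p\ ,\qquad(g_i)\longmapsto\sum q_ig_i\ ,
$$
and their reciprocals, are $\preceq1$, where $n$ is the degree of $\cR_\mu$.
\end{lemma}

\begin{proof}
On $\cF_n$, the Gaussian norm and $\sqrt{n!}\,\sup_{|x|\le1}|f(x)|$ agree up to factors $\preceq1$. So the upper bound is clear, and for the lower one we may use supremum norms.

Let $\omega_j$ be the weights of a finite set of nonconstant generators of $\cR$. Let $V_j$ be irreducible with unit highest weight vector $v_j$ of weight $\omega_j$, and set $E=\bigoplus V_j$, $v=(v_j)$.

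Given $0\ne f\in\cR_\mu$, write $\mu=\sum a_j\omega_j$ with $\sum a_j\le n$. There is an equivariant map $\iota_f:\bigotimes V_j^{\otimes a_j}\to\cF_n$, of norm $\|f\|$, sending $\bigotimes v_j^{\otimes a_j}$ to $f$. Then
$$
\tilde f(x,y)=\iota_f\Big(\bigotimes y_j^{\otimes a_j}\Big)(x)
$$
is a $G$-invariant polynomial on $V\times E$, of degree at most $2n$, with $\tilde f(x,v)=f(x)$. On $\bB=\{|x|\le1,\ |y_j|\le1\}$ we have $\sup|\tilde f|\preceq\sup|f|$. We lift vectors of polynomials entry by entry.

An invariant polynomial which vanishes on $V\times\{v\}$ belongs to the ideal $I$ of $V\times G_\bC v$. So, if $f$ is in the range of our map, $\tilde f$ belongs to the fixed module generated by the $\tilde q_i$ and $I^{\oplus p}$. Lemma \ref{division} gives $\tilde f\equiv\sum\tilde q_i\tilde g_i$ modulo $I$, with $\sup_\bB|\tilde g_i|\preceq\sup|f|$.

Averaging, we may take $\tilde g_i$ to be $G$-invariant. Then $\tilde g_i(\cdot,v)\in\cR$, because $U^+$ fixes $v$. Its component of weight $\mu-\al_i$ is the required $g_i$.
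\end{proof}

\subsection{Multiplication operators and the Weyl algebra}

By Harish-Chandra's isomorphism, there are finitely many Casimir operators $C_i$ of $G$ whose eigenvalues on the type $\mu$ are integers, depend polynomially on $\mu$, and together determine $\mu$. They act on $\cF$ as self-adjoint elements of $\cW^G$.

Consider a bounded number of types, all of size $O(1+n)$. A product of factors $(C_i-c')/(c-c')$, with integers $c\ne c'$, is equal to $1$ on a prescribed one of them and to $0$ on the others. We call it a {\it separating element}. It has bounded degree and coefficients $\preceq1$.

\begin{lemma}\label{realisation}
Let $e$ be a character of $Z$, $s\in\cR_{\al+e}$ and $s'\in\cR_\al$. For every $\mu$, the map $m(s)m(s')^*:\cR_\mu\to\cR_{\mu+e}$ is the restriction of an element of $\cW^{H^0}$ of $Z$-weight $e$, with bounded degree and coefficients $\preceq1$.
\end{lemma}

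\begin{proof}
We may assume that $\mu-\al$ is dominant, since otherwise the map is zero. Let $\{v_a\}$ be an orthonormal basis of weight vectors of the irreducible module $V_\al$, with $v_0$ the highest. Let $\iota,\iota':V_\al\to\cF$ be $H^0$-equivariant, with $\iota v_0=s$ and $\iota'v_0=s'$.

At most $\dim V_\al$ types occur in $V_\al^*\otimes V_\mu$. Let $z$ separate $\mu-\al$ from the others, and set
$$
W=\sum_a(\iota v_a)\,z\,(\iota'v_a)^*\ ,
$$
with adjoints taken in $\cF$. This operator is $H^0$-invariant. For $f\in\cR_\mu$, the vector $z(\iota'v_a)^*f$ has type $\mu-\al$. If $a\ne0$, its weight is strictly higher than $\mu-\al$, so it vanishes. If $a=0$, it is the orthogonal projection of ${s'}^*f$ onto $\cR_{\mu-\al}$, which is $m(s')^*f$.
\end{proof}

\subsection{Passing between different degrees}

\begin{proposition}\label{covering}
Let $\sigma$ be a finite-dimensional unitary $H$-module and $e\in\bZ$. There are $M_1,\dots,M_r\in(\cW_e\otimes\sigma)^H$ such that, for every $n$, the map
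$$
M=(M_1,\dots,M_r):(\cF_n)^r\longrightarrow\cF_{n+e}\otimes\sigma
$$
has the following properties. Its range is the sum of the $H$-isotypic components whose type occurs in $\cF_n$, and the reciprocals of its nonzero singular values are $\preceq1$.
\end{proposition}

\begin{proof}
Replace $V$ by $V\oplus\sigma^*$, and let $Z=\bT^2$ act by scalars on the two summands. The original spaces $\cF_n$ and $\cF_{n+e}\otimes\sigma$ become weight spaces of $Z$. Their weights differ by a character independent of $n$, which we again call $e$. We look for $H$-invariant elements of weight $e$ in the new Weyl algebra.

The subgroup of $H$ preserving the maximal torus and the positive roots meets every component of $H$. By \cite[Lemme 5.11]{BS}, it contains a finite subgroup $\Gamma$ with the same property. This group acts on $\cR$, permuting the weights.

Fix a subgroup $\Gamma'\subset\Gamma$ and an irreducible unitary $\Gamma'$-module $\varrho$, with orthonormal basis $\{u_l\}$. Denote isotypic components by $[\varrho]$. We shall find finitely many $M_a$ with this property:
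\begin{enumerate}
\item[$(*)$] if $\mu$ has stabiliser $\Gamma'$ and $\cR_\mu[\varrho]\ne0$, then each $f\in\cR_{\mu+e}[\varrho]$ equals $\sum M_af_a$, with $f_a\in\cR_\mu$ and $\|f_a\|\preceq\|f\|$.
\end{enumerate}
This suffices. Indeed, singular values can be computed on highest weight vectors, and the range required in the statement is spanned by the images of $H$-intertwiners, which map $\cR_\mu[\varrho]$ into $\cR_{\mu+e}[\varrho]$.

\smallskip
{\it Step 1: generators.}
Let $\Lambda$ be the lattice of weights fixed by $\Gamma'$. The ring $\bigoplus_{\mu\in\Lambda}\cR_\mu$ is finitely generated, being the ring of invariants of a subgroup of the torus. So it is finite over its subring $\cR'$ of $\Gamma'$-invariants, which has finitely many generators $s_i$, of weights $\omega_i$.

The sum of the spaces $\cR_{\mu+e}[\varrho]$, over all $\mu\in\Lambda$ with $\cR_\mu[\varrho]\ne0$, is an $\cR'$-submodule. It is therefore generated by the images of finitely many equivariant maps $\iota_j:\varrho\to\cR_{\mu_j+e}$, where $\cR_{\mu_j}[\varrho]\ne0$.

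\smallskip
{\it Step 2: injectivity.}
For an equivariant $\kappa:\varrho\to\cR_\al$, write $m(\kappa)(u\otimes g)=\kappa(u)g$. Let $m_\al$ be the column of the maps $m(\kappa)$, with $\kappa$ running over a basis of such maps. If $m_\al$ is injective on $\varrho\otimes\cR_\beta$, then so is $m_{\al+\omega_i}$, as we see by multiplying each $\kappa$ by $s_i$.

We claim that there is $k$ such that, for every $j$ and every set $I$ of indices, $m_\al$ is injective on $\varrho\otimes\cR_\beta$ whenever
$$
\al=\mu_j+k\omega\ ,\qquad\omega=\sum_{i\in I}\omega_i\ ,\qquad\beta\in\sum_{i\in I}\bN\omega_i\ .
$$

Multiplying by a monomial in the $s_i$, we reduce to $\beta\in\bN\omega$. Put $\cR^\omega=\sum_l\cR_{l\omega}$. The kernels of the maps $m_{\mu_j+k\omega}$ in $\varrho\otimes\cR^\omega$ decrease with $k$ and have torsion-free quotients, so they stabilise. We must show that any $g=\sum u_l\otimes g_l$ in all of them is zero.

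Fix an injective equivariant $\kappa_0:\varrho\to\cR_{\mu_j}$. For $h\in\cR_{k\omega}$ and $a\in\End\varrho$, the map $u\mapsto\sum_{\gamma\in\Gamma'}(\gamma h)\,\kappa_0(\gamma a\gamma\inv u)$ is equivariant. Hence
$$
\sum_{\gamma\in\Gamma'}(\gamma h)\;m(\kappa_0\gamma a\gamma\inv)g=0\qquad(h\in\cR^\omega)\ .
$$
Let $\Gamma_0$ be the kernel of the action of $\Gamma'$ on $\cR^\omega$. By Dedekind's lemma on the independence of characters, the sum over $\Gamma_0$ vanishes separately. Thus $m(\kappa_0a)g=0$ for all $a\in(\End\varrho)^{\Gamma_0}$.

The $g_l$ are fixed by $\Gamma_0$, so applying $\gamma\in\Gamma_0$ to this identity gives $m(\kappa_0\gamma a)g=0$. The operators $\gamma a$ span the algebra of all operators preserving the $\Gamma_0$-isotypic components of $\varrho$. With a basis adapted to these components, this algebra contains the coordinate projections. Therefore $\kappa_0(u_l)g_l=0$ for each $l$, and $g=0$.

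\smallskip
{\it Step 3: proof of $(*)$.}
The space $\cR_{\mu+e}[\varrho]$ is spanned by elements $\iota_j(u)\prod s_i^{a_i}$ with $\mu=\mu_j+\sum a_i\omega_i$. Set
$$
a'_i=\min(a_i,k)\ ,\qquad\iota=\iota_j\prod s_i^{a'_i}\ ,\qquad\al=\mu_j+\sum a'_i\omega_i\ .
$$
Only finitely many pairs $(\iota,\al)$ arise in this way. Our element lies in $m(\iota)(\varrho\otimes\cR_{\mu-\al})$. By Step 2, with $I=\{i:a_i>k\}$, the map $m_\al$ is injective on $\varrho\otimes\cR_{\mu-\al}$, so that its adjoint is onto.

Apply Lemma \ref{division-R} first to the set of pairs $(\iota,\al)$ having this injectivity property, then to each $m_\al$. There are finitely many possibilities for that set. We obtain
$$
f=\sum_{\iota,\kappa}m(\iota)m(\kappa)^*f_{\iota,\kappa}\ ,\qquad f_{\iota,\kappa}\in\cR_\mu\ ,\quad\|f_{\iota,\kappa}\|\preceq\|f\|\ .
$$
The operator $m(\iota)m(\kappa)^*=\sum_lm(\iota u_l)m(\kappa u_l)^*$ commutes with $\Gamma'$. By Lemma \ref{realisation}, it agrees on $\cR_\mu$ with some $W\in\cW^{H^0}$. If $z$ separates $\mu$ from its other $\Gamma$-conjugates, it also agrees on $\cR_\mu$ with
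$$
|\Gamma'|\inv\sum_{\gamma\in\Gamma}\gamma Wz\gamma\inv\ .
$$
This element is $H$-invariant, of weight $e$, with bounded degree and coefficients $\preceq1$. So we can take as $\{M_a\}$ a basis of the invariants of weight $e$ and of that bounded degree.
\end{proof}

Let $P_n$ be the orthogonal projection onto $\cF_n$. Denote by $\cK$ the Fr\'echet algebra of operators $x$ for which $\|P_mxP_n\|$ decreases rapidly in $m+n$.

\begin{corollary}\label{covariants}
For each $\sigma$ there are finitely many $M_a\in(\cW\otimes\sigma)^H$ and continuous linear maps $S_a:(\cK\otimes\sigma)^H\to\cK^H$ such that $x=\sum M_aS_a(x)$ for all $x\in(\cK\otimes\sigma)^H$.
\end{corollary}

\begin{proof}
Suppose that the type $\tau$ occurs in $\cF$ and in $\cF_m\otimes\sigma$. Its component in $\cF_m\otimes\sigma$ is contained in $(\cW\otimes\sigma)^H\cF[\tau]$. Since $(\cW\otimes\sigma)^H$ is finitely generated over $\cW^H$, the type $\tau$ occurs in some $\cF_n$ with $|m-n|$ bounded.

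On that component, take the right inverse of minimal norm of the map in Proposition \ref{covering}, with $e=m-n$. These right inverses are equivariant, have polynomial growth, and shift degrees boundedly. We obtain the $S_a(x)$ by composing them with $x$.
\end{proof}

\subsection{The spectral gap}

Let $\fA$ be a finite-dimensional $C^*$-algebra and $X_1,\dots,X_r\in\fA$ self-adjoint elements, with $1$ among them. Denote by $c(\fA;X)$ the least $c\ge1$ such that
\begin{equation}\label{control}
\big\|[T,\rho(x)]\big\|_\HS\le c\,\|x\|\,\eps(T)\ ,\qquad\eps(T)^2=\sum_j\big\|[T,\rho(X_j)]\big\|_\HS^2\ ,
\end{equation}
for all $x\in\fA$, all finite-dimensional $*$-representations $\rho$, and all operators $T$.

It suffices to test one faithful unital representation. Indeed, the squares of both sides add over the blocks of $T$ between irreducible or null summands, and null summands are covered by $X_j=1$. We shall often use the elementary inequality
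\begin{equation}\label{lipschitz}
\big\|[T,\psi(X)]\big\|_\HS\le{\rm Lip}\big(\psi_{|{\rm spec}\,X}\big)\,\big\|[T,X]\big\|_\HS\qquad(X=X^*)\ .
\end{equation}

\begin{theorem}\label{gap}
There are self-adjoint $W_1,\dots,W_r\in\cW^H$ such that, if $P$ is the projection onto $\cF_{\le n}$,
$$
c\big(\End(\cF_{\le n})^H;\,PW_1P,\dots,PW_rP\big)\preceq1\ .
$$
\end{theorem}

\begin{proof}
We take for the $W_j$ a self-adjoint basis of the invariants up to a sufficiently large degree. In the first two steps we prove the analogous statement for $\End(\cF_n)^H$, using only elements of $\cW_0^H$.

\smallskip
{\it Step 1: $H$ connected.}
Take $Z=\bT$, and use the representation on the sum of the $\cR_\mu\subset\cF_n$. The Casimir operators bound the off-diagonal blocks of $T$ by a multiple of $\eps(T)$. It remains to show that $\|T\|_\HS\preceq\eps(T)$ when $T\in\End(\cR_\mu)$ has trace zero.

We may assume that $T$ is self-adjoint, with $\|T\|_\HS=1$. Put $d=\dim\cR_\mu\preceq1$. The spectrum of $T$ has a gap of length at least $d^{-3/2}$. By \eqref{lipschitz}, there is a spectral projection $Q\ne0,1$ with $\eps(Q)\le d^{3/2}\eps(T)$. We must bound $\eps(Q)$ from below.

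Consider the ideal
$$
J=\bigoplus_{\al,\beta}\ker\big(\cR_\al\otimes\cR_\beta\longrightarrow\cR_{\al+\beta}\big)\subset\cR\otimes\cR\ ,
$$
where the arrow is multiplication. Choose generators $q_i$ of $J$, each lying in some $\cR_\al\otimes\cR_\beta$, and define on $\cR_\mu\otimes\cR_\mu$
$$
\Delta=\sum_im(q_i)m(q_i)^*\ .
$$
Its kernel is $J^\perp$. Lemma \ref{division-R}, for $G\times G$ acting on $V\oplus V$, shows that $\|u\|\preceq\|\Delta u\|$ for $u\in J$. By Lemma \ref{realisation}, $\Delta$ is a combination of the $W_j\otimes W_{j'}$ with coefficients $\preceq1$. Hence $\|[Q\otimes1,\Delta]\|\preceq\eps(Q)$.

For $x\in V$, let $v=v_x\in\cR_\mu$ be the reproducing kernel, $\lan f,v_x\ran=f(x)$. Then $v\otimes v\perp J$, and so
$$
\|\Delta(Qv\otimes v)\|\preceq\eps(Q)\|v\|^2\ .
$$
The same bound follows for the component of $Qv\otimes v$ in $J$. Now $J$ contains the antisymmetric tensors, and the antisymmetric part of $Qv\otimes v$ has norm $\|Qv\|\,\|(1-Q)v\|/\sqrt2$. We conclude that
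\begin{equation}\label{dichotomy}
\|Qv_x\|\,\|(1-Q)v_x\|\le\eta\,\|v_x\|^2\quad(x\in V)\ ,\qquad\text{with }\eta\preceq\eps(Q)\ .
\end{equation}

Suppose that $\eta<1/2$. The set where $v_x\ne0$ is the complement of a proper complex algebraic subset, hence connected. On it, $t(x)=\|Qv_x\|^2/\|v_x\|^2$ is continuous and satisfies $t(1-t)\le\eta^2$, so it never equals $1/2$. Replacing $Q$ by $1-Q$ if necessary, we have $t<1/2$, and then $t\le2\eta^2$ everywhere. Integration against the Gaussian measure gives
$$
1\le{\rm rank}\,Q=\int\|Qv_x\|^2\le2\eta^2\int\|v_x\|^2=2\eta^2d\ .
$$
In all cases $\eta\ge(2d)^{-1/2}$, as required.

\smallskip
{\it Step 2: $H$ arbitrary.}
Let $\sigma=\bC[H/H^0]$. For $x\in\End(\cF_n)^{H^0}$, let $\delta(x)$ be the diagonal operator on $\cF_n\otimes\sigma$ with entries $\gamma x\gamma\inv$, $\gamma\in H/H^0$. It commutes with $H$.

Take $M$ from Proposition \ref{covering} with $e=0$. We may assume that its first component is $f\mapsto f\otimes\sum_\gamma\gamma$. The range of $M$ is a sum of isotypic components, so it is preserved by $\delta(x)$. With $S=M^*M$, and with $S^{-1/2}$ defined as $0$ on $\ker S$, the formula
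$$
\rho(x)=S^{-1/2}M^*\delta(x)MS^{-1/2}
$$
therefore defines a $*$-representation on $(\cF_n)^r$.

Given $T\in\End(\cF_n)$, let it act diagonally on $(\cF_n)^r$. For fixed $W\in\cW_0^{H^0}$, the entries of $S$ and of $M^*\delta(W)M$ are fixed elements of $\cW_0^H$. By \eqref{lipschitz} and Proposition \ref{covering}, the commutators of $T$ with $S^{\pm1/2}$, and hence with $\rho(W)$, have norm $\preceq\eps(T)$.

Step 1, applied to $H^0$ in the representation $\rho$, now gives $\|[T,\rho(x)]\|_\HS\preceq\|x\|\eps(T)$ for all $x$. If $x$ is $H$-invariant, the $(1,1)$ entry of $S^{1/2}\rho(x)S^{1/2}$ is $|H/H^0|\,x$. This proves \eqref{control} for $\End(\cF_n)^H$.

\smallskip
{\it Step 3: different degrees.}
Say that a contraction $x$ is controlled if $\|[T,x]\|_\HS\preceq\eps(T)$ for all $T\in\End(\cF_{\le n})$. The $P_m$, $m\le n$, are controlled, by \eqref{lipschitz} applied to the Euler operator. Step 2, applied to $P_mTP_m$, then shows that all contractions in $\End(\cF_m)^H$ are controlled.

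Let $\cH_{\tau,m}$ be the multiplicity space of $\tau$ in $\cF_m$. The finitely generated algebra $\cW^H$ acts irreducibly on $\bigoplus_m\cH_{\tau,m}$. So, if $m<m'\le n$ are consecutive degrees in which $\tau$ occurs, $m'-m$ is bounded independently of $\tau$.

By Proposition \ref{covering}, with $\sigma$ trivial, one of finitely many fixed elements of $\cW^H$ induces a map $\cH_{\tau,m}\to\cH_{\tau,m'}$ whose norm has reciprocal $\preceq1$. Multiply it on the two sides by contractions in $\End(\cF_{m'})^H$ and $\End(\cF_m)^H$, and rescale. This shows that all rank-one partial isometries from $\cH_{\tau,m}$ to $\cH_{\tau,m'}$, and their adjoints, are controlled.

Each matrix unit of $\End(\cF_{\le n})^H$ is thus a product of at most $n+1$ controlled contractions, and so is controlled. Since the number of matrix units is $\preceq1$, the proof is complete.
\end{proof}

We convert the gap into an explicit formula by a second moment argument, familiar from the theory of unitary designs, cf. \cite{HL}.

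\begin{corollary}\label{words}
Let $X_j=PW_jP$ and $t=(1+\max\|X_j\|)\inv$. Each $x\in\End(\cF_{\le n})^H$ is a finite sum $\sum c_wU_w$, where each $U_w$ is a product of $\ell\preceq1$ factors $1$ or $e^{\pm itX_j}$, and $\sum|c_w|\preceq\|x\|$.
\end{corollary}

\begin{proof}
Represent $\fA=\End(\cF_{\le n})^H$ without multiplicities, on $\bigoplus\cH_\tau$. Let $U$ be equal to $1$ with probability $1/2$, and uniformly distributed among the $e^{\pm itX_j}$ otherwise. The operator $\Pi(T)=\mathbb E\,UTU^*$ is self-adjoint for the Hilbert--Schmidt product, with $0\le\Pi\le1$, and
$$
\lan(1-\Pi)T,T\ran=\tfrac12\,\mathbb E\,\|[T,U]\|_\HS^2\ge c\,t^2\eps(T)^2\ .
$$
Let $\Pi_\infty(T)=\int uTu^*\,du$, the integral being over the unitary group of $\fA$. Theorem \ref{gap} gives $\|T-\Pi_\infty T\|_\HS\preceq\eps(T)$. Hence $\|\Pi^\ell-\Pi_\infty\|\le e^{-\ell/\ell_0}$ with $\ell_0\preceq1$.

In other words, the second moments of the entries of a product $U_w$ of $\ell$ independent copies of $U$ are within $e^{-\ell/\ell_0}$ of those of a Haar unitary. If $d$ acts on $\cH_\tau$ by the scalar $\dim\cH_\tau$, Schur orthogonality gives $x=\int\tr(dxu^*)\,u\,du$. So, for some $\ell\preceq1$,
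$$
\big\|x-\mathbb E\,\tr(dxU_w^*)\,U_w\big\|\le\tfrac12\|x\|\qquad(x\in\fA)\ .
$$
The coefficients $\tr(dxU_w^*)$ are $\preceq\|x\|$ in modulus. Iterating on the remainder, with the same $\ell$, gives the result.
\end{proof}

\section{Families of twisted group algebras}\label{sec-families}

\subsection{Bases and Schwartz functions}

A {\it base} is a $K$-invariant real algebraic subset $B$ of a Euclidean $K$-module, nonsingular and of pure dimension. An invariant Zariski open subset of $B$ has the form $\{q\ne0\}$ for an invariant polynomial $q$. We regard it as a base by adding the coordinate $1/q$.

Let $\cO$ be the ring of functions $p/q$, where $p,q$ are polynomials and $q$ is invariant with no zeros on $B$. We call these functions {\it regular}, and put $\lan b\ran=(1+|b|^2)^{1/2}$.

We differentiate on $B$ along the tangential projections of the coordinate vector fields. A smooth map from $B$ to a Fr\'echet space is {\it tempered} if each seminorm of each derivative is $O(\lan b\ran^m)$ for some $m$. It is {\it Schwartz} if this holds for all $m\in\bZ$. We use the following facts.
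\begin{enumerate}
\item[(a)] If $B'\subset B$ is algebraic, $\cS(B\setminus B')$ is the space of functions in $\cS(B)$ vanishing to infinite order on $B'$.
\item[(b)] If $B'$ is also nonsingular, the restriction $\cS(B)\to\cS(B')$ is onto. By Hadamard's lemma, its kernel is generated by the polynomials vanishing on $B'$.
\item[(c)] If $c_1,\dots,c_m$ are homogeneous generators of the polynomial invariants of a Euclidean $K$-module $E$, composition with $(c_1,\dots,c_m)$ maps $\cS(\bR^m)$ onto $\cS(E)^K$.
\end{enumerate}
For (a) and (b) see \cite{AG,dC}. Statement (c) is the Schwartz form of the theorem of Schwarz and Mather \cite[Sect.~6]{ADR2}. By nuclearity, the two surjectivity statements remain true for functions with values in a Fr\'echet space.

By a {\it bundle} over $B$ we mean an equivariant family of subspaces of a Euclidean $K$-module, whose orthogonal projections are regular. Kernels and images of regular equivariant maps of constant rank are bundles, and so are orthogonal complements. The total space of a bundle is a base.

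\subsection{Families}

Let $\fm$ be a bundle with a regular equivariant nilpotent Lie bracket and a regular invariant real $2$-cocycle $\omega$. Let $\fm_b\oplus\bR\mathbf z$ be the central extension of $\fm_b$ defined by $\omega_b$.

Denote by $\cS_b$ the convolution algebra of functions on the corresponding simply connected group which satisfy $f(x\exp t\mathbf z)=e^{-it}f(x)$ and are Schwartz on $\fm_b$. Convolution is taken with respect to the Euclidean measure of $\fm_b$. The Schwartz functions on the total space of $\fm$ then form an algebra $\cS(\fm)$.

Let $\fU(\fm)$ be the algebra generated by $\cO$ and the regular sections of $\fm$ in the fibrewise enveloping algebras, modulo $\mathbf z=i$. It acts on $\cS(\fm)$ by left convolution.

\begin{definition}
A {\rm family} is such a triple $(B,\fm,\omega)$, together with equivariant $*$-homomorphisms $\theta_b:\cS(N)\to\cS_b$ and $\theta:\fU\to\fU(\fm)$, subject to the following conditions.
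\begin{enumerate}
\item[\rm(F1)] Each $\theta_b$ is onto, and $\theta_b(F)(x)$ is smooth in $(b,x)$. For each derivative $\de$ on the total space and each $k$, there are $m$ and a Schwartz norm such that $|\de\,\theta_b(F)(x)|\le\|F\|_\cS\lan b\ran^m\lan x\ran^{-k}$.
\item[\rm(F2)] $\theta_b(DF)=\theta(D)\theta_b(F)$, and $\fU(\fm)=\cO^K\theta(\fU)$.
\end{enumerate}
\end{definition}

Families restrict to smaller bases. The {\it initial family} has $B$ equal to a point, $\fm=\fn$, $\omega=0$ and $\theta$ the identity. We write $D$ for $\theta(D)$ when no confusion is possible.

Composing $\theta_b$ with a faithful nondegenerate continuous $*$-representation of $\cS_b$, such as the regular one, gives a unitary representation $\pi_b$ of $N$. We regard $f\in\cS(\fm)$ as a field of operators $f(b)$ in these representations. A map $\Phi:B\to\cC$ with $\Phi(kb)=\Phi(b)$ for $k\in K$ is said to {\it represent} the field $\pi_b(\Phi(b))$. For $f\in\cS(\fm)$, this means that
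$$
\theta_b\big(\vartheta(\Phi(b))F\big)=f(b)\,\theta_b(F)\qquad(F\in\cS(N))\ ,
$$
so the notion does not depend on the chosen representations.

By (F2) and averaging, $\fU(\fm)^K=\cO^K\theta(\fU^K)$. Consequently:
\begin{equation}\label{tempered}
\text{\it if $D\in\fU(\fm)^K$ and $k$ is large, $DR^k$ has a tempered representative.}
\end{equation}

\subsection{The inductive statement}

Let $\cS(\fm)_\fin$ be the space of $K$-finite elements of $\cS(\fm)$. We say that a family has {\it Property} (P) if
\begin{enumerate}
\item[(P1)] $\cS(\fm)_\fin=\fU(\fm)\,\cS(\fm)^K$, in the sense of finite sums;
\item[(P2)] every $f\in\cS(\fm)^K$ has a representative in $\cS(B;\cC)^K$.
\end{enumerate}
For the initial family, (P2) is Theorem \ref{envelope}. Condition (P1) is needed to carry the induction.

Let $\cB$ be the space of all $f\in\cS(\fm)^K$ such that every $L^kf$ has a representative in $\cS(B;\cC)^K$. By \eqref{tempered}, it is a left $\fU(\fm)^K$-module. Call a sequence $\Phi_n\in\cS(B;\cC)^K$ {\it rapid} if $2^{nk}\Phi_n\to0$ for every $k$.

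\begin{lemma}\label{lifting}
If $\{\Phi_n\}$ is rapid, then $\sum_n\chi_n[L]\Phi_n$ represents an element of $\cB$. Every element of $\cB$ is obtained in this way.
\end{lemma}

\begin{proof}
The Schwartz norms of $t^k\chi_n(t)$ grow polynomially in $2^n$. So the first statement follows from Section \ref{sec-M} and (F1).

Conversely, let $\Phi^{(k)}$ represent $L^kf$. The element $(t^{-k}\psi_n)[L]\,\Phi^{(k)}$ represents $\psi_n(L)f$. Its $p$-th seminorm is at most $C_{k,p}2^{n(c_p-k)}$, with $c_p$ independent of $k$. Taking $k=k(n)$ tending to infinity slowly enough, we obtain a rapid sequence as required.
\end{proof}

\section{Taylor developments on singular sets}\label{sec-taylor}

\begin{proposition}\label{taylor}
Let $B'\subset B$ be an invariant, nonsingular algebraic subset of pure dimension. If Property {\rm(P)} holds over $B'$ and over $B\setminus B'$, then it holds over $B$.
\end{proposition}

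\begin{proof}
Let $Y$ be a finite-dimensional invariant space of real polynomials generating the ideal of $B'$. Let $|y|^2$ be the sum of the squares of a basis of $Y$, orthonormal for an invariant inner product. We write $\cS$ for $\cS(\fm)$.

\smallskip
{\it The formal development.}
By (b) and averaging, rapid sequences on $B'$ extend to rapid sequences on $B$. So (P2) over $B'$ and Lemma \ref{lifting} show that every invariant Schwartz function over $B'$ is the restriction of an element of $\cB$. Together with (P1) over $B'$ and (b), this gives
$$
\cS_\fin=\theta(\fU)\,\cB+Y\cS_\fin\ .
$$
The coefficients of the elements of $Y$ have been made $K$-finite by projecting on finitely many types.

Let $f\in\cS$ be isotypic of type $\sigma$. Iterating and projecting on that type, we find $f_j\in\big(Y^j\theta(\fU)\big)[\sigma]\,\cB$ such that
\begin{equation}\label{development}
f-\sum_{j<k}f_j\in Y^k\cS\qquad(k\in\bN)\ .
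\end{equation}

The algebra $\fU\otimes{\rm Sym}(Y)$ is the enveloping algebra of $\fn\oplus Y$, and it is graded by the degree in $Y$. By Hilbert's theorem, its invariants have finitely many homogeneous generators. Its component of type $\sigma$ is generated over them, as a right module, by finitely many homogeneous elements $u_a$. For trivial $\sigma$ we take the single generator $1$.

Mapping this algebra into $\fU(\fm)$, we obtain $f_j=\sum_au_af_{a,j}$. Each $f_{a,j}$ is a finite sum of terms
\begin{equation}\label{term}
g=D_1\cdots D_\ell\,\beta\ ,\qquad D_i\in\big(Y\fU(\fm)\big)^K\ ,\quad\beta\in\cB\ ,
\end{equation}
with $\ell\ge cj-C$ for fixed $c,C>0$.

\smallskip
{\it Cutting off a term.}
For $g$ as in \eqref{term}, choose $0=m_0<m_1<\dots<m_\ell$ increasing fast enough, and write
$$
g=X_1\cdots X_\ell\,L^{m_\ell}\beta\ ,\qquad X_i=L^{m_{i-1}}D_iR^{m_i}\ .
$$
By \eqref{tempered}, $X_i$ has a tempered representative $x_i$. Since $L^{m_{i-1}}D_i\in Y\cO^K\theta(\fU)$, we also have $\|X_i(b)\|\le C|y(b)|\lan b\ran^s$ for some $s\in\bN$. Set
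$$
\eta_\eps=\chi\big(\eps^{-2}|y(b)|^2\lan b\ran^{2s}\big)\ ,\qquad0<\eps<1\ .
$$
We claim that $\eta_\eps g$ is $O(\eps^{\ell-c_p})$ in the $p$-th seminorm of $\cS$, and that it has a representative satisfying the same estimate in $\cS(B;\cC)^K$. Here the exponents $c_p$ depend neither on $g$ nor on $\ell$.

The first assertion holds because $g\in Y^\ell\cS$. For the second, note that $\|X_i(b)\|\le\delta=2C\eps$ on the support of $\eta_\eps$. Apply the function $t\mapsto t\chi(t/\delta)$ to the real and imaginary parts of $x_i$, and call $x_{i,\eps}$ the resulting element. It still represents $X_i$ on the support of $\eta_\eps$, and its $C^*$-norm is $O(\eps)$ everywhere. By Lemma \ref{calculus}, its derivatives of order at most $p$ are $O(\eps^{-c'_p}\lan b\ran^{C'})$ in the norm $\|\ \|_{(p)}$, where $c'_p$ depends only on $p$.

If $\Phi$ represents $L^{m_\ell}\beta$, then $\eta_\eps x_{1,\eps}\cdots x_{\ell,\eps}\Phi$ represents $\eta_\eps g$. A derivative of order at most $p$ affects at most $p$ factors. By \eqref{leibniz}, only one factor at a time has to be measured in $\|\ \|_{(p)}$. So at least $\ell-p-1$ factors contribute $O(\eps)$, and the claim follows.

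\smallskip
{\it Summation.}
Multiply each term of each $f_{a,j}$ by its own cutoff $\eta_\eps$. Since $\ell\to\infty$ with $j$, we can choose the parameters $\eps$ so that, for each $a$, the sum over $j$ converges in $\cS^K$ and the sum of the representatives converges in $\cS(B;\cC)^K$. Call $f^a$ this sum.

Each cutoff equals $1$ near $B'$. So, by \eqref{development}, $f-\sum u_af^a$ vanishes to infinite order over $B'$. By (a), it is a $K$-finite Schwartz function over $B\setminus B'$.

Now (P1) over $B\setminus B'$, in the form $\cS_\fin=\theta(\fU)\cS^K$, gives (P1) over $B$. For trivial $\sigma$, (P2) over $B\setminus B'$ gives (P2) over $B$, because Schwartz representatives extend by zero.
\end{proof}

\begin{corollary}\label{generic}
Suppose that every nonempty base which is Zariski locally closed in $B$ has a nonempty invariant Zariski open subset over which {\rm(P)} holds. Then {\rm(P)} holds over $B$.
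\end{corollary}

\begin{proof}
Apply the hypothesis to the nonsingular locus of top dimension of successive algebraic subsets. We obtain a chain $B=Z_0\supset Z_1\supset\dots\supset Z_s=\emptyset$ of invariant algebraic sets, such that each $Z_i\setminus Z_{i+1}$ is a base with Property (P). This base is closed in $B\setminus Z_{i+1}$, with complement $B\setminus Z_i$. Proposition \ref{taylor} then gives (P) over $B\setminus Z_i$, by induction on $i$.
\end{proof}

\section{Reductions}\label{sec-reductions}

We consider families of the form $\fm=\fw\oplus\fl$. The sum is a direct sum of Lie algebras, orthogonal both for $\omega$ and for the inner product, and $\fw$ is abelian with $\omega$ nondegenerate on it. The two constructions below lower the rank of $\fl$.

\subsection{Central Fourier transforms}

Let $\fr\subset\fl$ be a central subbundle with $\omega(\fr,\fl)=0$. Let $B^\sharp$ be the total space of $\fr$, with points $(b,\zeta)$. Let $\fm^\sharp$ be the pull-back of $\fr^\perp\subset\fm$, with the quotient bracket and the cocycle $\omega(X,X')+\lan\zeta,[X,X']\ran$. The partial Fourier transform
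$$
f^\sharp(b,\zeta;x)=\int_{\fr_b}f(b;x+t)\,e^{i\lan\zeta,t\ran}\,dt
$$
is an equivariant $*$-isomorphism of $\cS(\fm)$ onto $\cS(\fm^\sharp)$, and it preserves the estimates in (F1).

The corresponding map $\fU(\fm)\to\fU(\fm^\sharp)$ sends a section $t$ of $\fr$ to $i\lan\zeta,t\ran$. Its image contains all polynomials in $(b,\zeta)$, and so generates $\fU(\fm^\sharp)$ over the invariant regular functions. Thus $\fm^\sharp$ is a family.

\begin{proposition}\label{central}
If $\fm^\sharp$ has Property {\rm(P)}, so does $\fm$.
\end{proposition}

\begin{proof}
Condition (P1) is immediate, since invariant regular coefficients can be absorbed in $\cS(\fm^\sharp)^K$.

Let $f\in\cS(\fm)^K$. By Lemma \ref{lifting}, $f^\sharp$ is represented by $\sum\chi_n[L]\Phi_n$, with $\{\Phi_n\}$ rapid on $B^\sharp$. Let $c=(c_1,\dots,c_m)$ be real homogeneous generators of the invariant polynomials in $(b,\zeta)$. By (b) and (c), there is a rapid sequence $\Psi_n\in\cS(\bR\times\bR^m;\cC)$ such that
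$$
\Phi_n(b,\zeta)=\Psi_n\big(|b|^2,c(b,\zeta)\big)=\int_{\bR^m}e^{it\cdot c(b,\zeta)}\,\widehat\Psi_n(|b|^2,t)\,dt\ .
$$

Each $c_j$ comes from a central self-adjoint element of $\fU(\fm)^K$. By \eqref{tempered}, the field $\chi_{n+1}(L)c_j\chi_{n+1}(L)$ over $B$ has a self-adjoint representative $x_{j,n}(b)$, all of whose derivatives grow polynomially in $2^n\lan b\ran$. By Lemma \ref{calculus},
$$
\Phi(b)=\sum_n\int_{\bR^m}\exp\Big(i\sum_jt_jx_{j,n}(b)\Big)\,\chi_n[L]\,\widehat\Psi_n(|b|^2,t)\,dt
$$
belongs to $\cS(B;\cC)^K$.

In the representation $\pi_{b,\zeta}$, the element $x_{j,n}(b)$ becomes $c_j(b,\zeta)\chi_{n+1}(L)^2$, and $\chi_{n+1}=1$ on the support of $\chi_n$. Hence $\pi_{b,\zeta}(\Phi(b))=f^\sharp(b,\zeta)$ for all $\zeta$. This means that $\Phi$ represents $f$.
\end{proof}

\subsection{Kirillov's reduction}

Let $\fy\subset\fl$ be a central subbundle with $\omega(\fy,\fy)=0$, such that no nonzero element of $\fy$ is $\omega$-orthogonal to $\fl$. Set
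$$
\fl_0=\{X\in\fl:\omega(X,\fy)=0\}\ .
$$
By the cocycle identity, $\fl_0\supset\fy+[\fl,\fl]$. Decompose $\fl$ orthogonally as $\fx\oplus\fl_1\oplus\fy$, with $\fl_0=\fl_1\oplus\fy$. Then $\omega$ pairs $\fx$ and $\fy$ perfectly, and $\fl_1\cong\fl_0/\fy$ inherits a bracket and a cocycle.

\begin{proposition}\label{kirillov}
There is a family $\fm'=(\fw\oplus\fx\oplus\fx)\oplus\fl_1$ over $B$, with the standard symplectic form on $\fx\oplus\fx$, which has Property {\rm(P)} if and only if $\fm$ does.
\end{proposition}

\begin{proof}
The summand $\fw$ plays no part, and we omit it. Work in the extended group of $\fl_b$. For $s,t\in\fx_b$ and $X\in(\fl_1)_b$, set
$$
k_f(s,t;X)=\int_{\fy_b}f\big(\exp s\,\exp X\,\exp y\,\exp(-t)\big)\,dy\ .
$$
This is the kernel of $f$ in the representation induced from the twisted regular representation of $\fl_1$. So $f\mapsto k_f$ is an equivariant $*$-homomorphism into the algebra of kernels on $\fx\times\fx$ with values in the twisted algebra of $\fl_1$.

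Write $\exp s\exp X\exp(-t)=\exp v\exp y'\exp u\mathbf z$, with $v\in\fx\oplus\fl_1$ and $y'\in\fy$. Commuting $\exp y$ with $\exp(-t)$ gives
$$
k_f(s,t;X)=e^{-iu+i\omega(t,y')}\int_{\fy_b}f(\exp v\exp y)\,e^{-i\omega(t,y)}\,dy\ .
$$
Here $u,y',v$ are polynomials in $(s,t,X)$ with regular coefficients. The map $(s,t,X)\mapsto(v,t)$ has an inverse of the same kind, obtained by solving $\exp s\exp X=\exp v\exp t$ modulo $\fy\oplus\bR\mathbf z$.

So $f\mapsto k_f$ is composed of a partial Fourier transform, a polynomial change of variables, and multiplications by polynomial phases. The Weyl transform, which turns kernels on $\fx\times\fx$ into the twisted algebra of $\fx\oplus\fx$, is of the same nature. We obtain an isomorphism $\cS(\fm)\cong\cS(\fm')$, fibre by fibre, which preserves the estimates in (F1).

In the induced representation, $X\in\fl_0$ acts as multiplication by the class of ${\rm Ad}(\exp(-s))X$. In particular, $y\in\fy$ acts as $-i\omega(s,y)$, so the image of $\fU(\fm)$ contains all polynomials in $s$. Since ${\rm Ad}(\exp s)$ is polynomial in $s$, the image then contains the sections of $\fl_1$. Finally, $X\in\fx$ acts as $-\de_X$ plus a polynomial in $s$ with values in $\fl_1\oplus\bR\mathbf z$.

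Hence $\fU(\fm)$ is mapped onto $\fU(\fm')$. Transporting $\theta$ makes $\fm'$ a family, and (P1), (P2) are the same statements for the two families.
\end{proof}

\section{Symplectic families}\label{sec-symplectic}

\begin{proposition}\label{symplectic}
Suppose that $B\ne\emptyset$, that $\fm$ is abelian and that $\omega$ is nondegenerate. Then {\rm(P)} holds over a nonempty invariant Zariski open subset of $B$.
\end{proposition}

The proof takes up this section.

\subsection{Trivialisation and proof of (P1)}

There are finitely many conjugacy classes of stabilisers $H=K_b$. For each $H$, the fibres $\fm_b$ are submodules of a fixed module, so they fall into finitely many isomorphism classes $V$ of symplectic $H$-modules. We give each $V$ an invariant compatible complex structure.

Partition the orbit space into finitely many semialgebraic pieces according to $(H,V)$. Over each piece, choose semialgebraically a point $b$ of the orbit with $K_b=H$, and an isomorphism $V\to\fm_b$. These choices are Nash, and give local diffeomorphisms as below, outside a set of lower dimension \cite{BCR}.

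Remove from $B$ the Zariski closure of an invariant semialgebraic set of smaller dimension. We may then assume that $B$ is a finite disjoint union of open Nash submanifolds $K/H\times\Omega$, with $\fm_{|\Omega}=\Omega\times V$. It suffices to treat one of them.

We take $\pi_b$ on the Fock space of $V$. The Weyl transform identifies
$$
\big(\cS(\fm)\otimes\sigma\big)^K=\cS\big(\Omega;(\cK\otimes\sigma)^H\big)\ ,\qquad\cS(B;\cC)^K=\cS(\Omega;\cC)\ .
$$
Each element of $\fU(\fm)$ becomes a map $\Omega\to\cW$ of bounded degree, with Nash, hence tempered, coefficients.

Conversely, every constant $W\in(\cW\otimes\sigma)^H$ can be written as
\begin{equation}\label{constants}
W=\sum_pa_p(b)\,\theta(D_p)\ ,\qquad D_p\in(\fU\otimes\sigma)^K\ ,\quad a_p\text{ Nash on }\Omega\ .
\end{equation}
Indeed, the polynomial covariants between two $K$-modules form a finitely generated module, whose values at $b$ are all the $K_b$-fixed vectors. So finitely many elements of $(\fU(\fm)\otimes\sigma)^K$ span, at each $b\in\Omega$, the elements of $(\cW\otimes\sigma)^H$ of degree at most $\deg W$. The coefficients of minimal norm expressing $W$ are Nash functions, and \eqref{constants} follows from (F2).

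Corollary \ref{covariants} and \eqref{constants} now give (P1).

\subsection{Approximate representatives}

Choose a Hilbert--Schmidt orthonormal basis $\{e_i\}$ of $\cK^H$, with each $e_i$ in some $P_m\cK^HP_{m'}$, and put $n_i=\max(m,m')$. Then $\cK^H$ consists of the sums $\sum c_ie_i$ with $c_i$ rapidly decreasing in $n_i$. Moreover, $\sum(1+n_i)^{-C}<\infty$ for large $C$.

For a parameter $\nu\ge2$, set $\la=\nu(1+n_i)\lan b\ran$. Consider smooth functions of $b\in\Omega$, with values in a Fr\'echet space, which also depend on $i$ and $\nu$. We call such a function {\it moderate} if each seminorm of each derivative in $b$ is $O(\la^C)$ for some $C$. We call it {\it negligible} if this holds for all $C\in\bZ$.

\begin{lemma}\label{approximation}
There is a moderate $g_i(b)\in\cC$ such that $e_i-\pi_b(g_i(b))$ is negligible in $\cK^H$.
\end{lemma}

\begin{proof}
Write $n=n_i$, and let $P$ be the projection onto $\cF_{\le n}$. For fields of operators, $X\approx X'$ means that $\|X-X'\|=O(\la^{-C})$ for every $C$. Say that a field is {\it admissible} if it has a moderate representative.

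By Lemma \ref{calculus}, admissibility is preserved by the following operations:
\begin{itemize}
\item products of a fixed number of factors;
\item linear combinations with moderate total mass, the coefficients being independent of $b$;
\item applying a fixed Schwartz function to a self-adjoint field;
\item products of a moderate number of exponentials $e^{iX}$, with $X$ self-adjoint.
\end{itemize}

Since $\theta(L)$ has bounded degree and tempered coefficients, there is $s$ such that
$$
\|L^kWP\|\le C_{k,W}\,\la^{sk+\deg W}\qquad(k\in\bN,\ W\in\cW)\ .
$$
Put $\Theta=\chi(L/\la^{s+1})$. It follows that
\begin{equation}\label{cutoff}
(1-\Theta)WP\approx0\qquad\text{for each fixed }W\in\cW\ .
\end{equation}
The field $\Theta$ is admissible. By \eqref{constants}, so are $W\Theta$ and $\Theta W$ for each fixed $W\in\cW^H$.

Let $\cE$ be the Euler operator. For $m\le n$, consider the admissible field
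$$
Y_m=\Theta(\cE-m)^2\Theta+(1-\Theta)^2\ .
$$
By \eqref{cutoff}, $Y_mP_m\approx0$. On the other hand,
$$
\|(1-P_m)v\|\le\|(\cE-m)\Theta v\|+\|(1-\Theta)v\|\ ,
$$
so that $Y_m\ge\frac12(1-P_m)$. Thus $Y_m\approx(1-P_m)Y_m(1-P_m)$, and the latter operator has kernel $\cF_m$ and no spectrum in $(0,\frac12)$. Hence $\chi(8Y_m)\approx P_m$.

Summing over $m\le n$ gives an admissible self-adjoint field $\tilde P\approx P$. With $W_j$ as in Theorem \ref{gap}, we then have
$$
\tilde X_j:=\tilde P\,\Theta W_j\Theta\,\tilde P\approx PW_jP\ .
$$

Write $e_i=\sum c_wU_wP$ as in Corollary \ref{words}, and let $\tilde U_w$ be the same words in the $e^{\pm it\tilde X_j}$. The lengths of the words and $\sum|c_w|$ are moderate. By Duhamel's formula, $\tilde U_w\approx U_w$ uniformly in $w$. So the field
$$
\Theta\sum_wc_w\tilde U_w\tilde P
$$
is admissible and $\approx e_i$.

We choose its representative $g_i$ with $\chi(\cdot/\la^{s+1})[L]$ as first factor. By Section \ref{sec-M}, $\vartheta g_i$ is moderate in $\cS(N)^K$. By (F1), $\pi_b(g_i)$ is moderate in $\cK^H$.

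It remains to observe that a function which is moderate in $\cK^H$ and $\approx0$ is negligible. For the seminorms of $\cK$, take the geometric mean of the two available bounds on each block $P_mxP_{m'}$. For derivatives in $b$, apply Landau's inequality repeatedly along integral curves of the vector fields, over times $\la^{-C}$.
\end{proof}

\subsection{Proof of (P2)}

Define a linear operator $r(b)$ on the Hilbert--Schmidt completion of $\cK^H$ by
$$
r(b)e_i=e_i-\pi_b(g_i(b))\ .
$$
By Lemma \ref{approximation}, $r(b)$ maps this Hilbert space continuously into $\cK^H$, with all derivatives in $b$ bounded. If $\nu$ is fixed large enough, $\|r(b)\|\le1/2$ for all $b$.

Given $f\in\cS(\Omega;\cK^H)$, the function
$$
(1-r)\inv f=f+r(1-r)\inv f
$$
therefore belongs to $\cS(\Omega;\cK^H)$. Write it as $\sum c_i(b)e_i$. The $c_i$ and their derivatives decrease rapidly in $(1+n_i)\lan b\ran$, so $\Phi=\sum c_ig_i$ belongs to $\cS(\Omega;\cC)$. Finally,
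$$
\pi_b(\Phi(b))=(1-r(b))\sum c_i(b)e_i=f(b)\ .
$$
This completes the proof of Proposition \ref{symplectic}.\qed

\section{Conclusion of the proofs}\label{sec-conclusion}

\begin{proof}[Proof of Theorem \ref{envelope}]
We show that every family $\fm=\fw\oplus\fl$ has Property (P), by induction on the rank of $\fl$. By Corollary \ref{generic}, it is enough to obtain (P) over some nonempty invariant Zariski open subset of the base.

Let $\fc$ be the centre of $\fl$, and set
$$
\fr=\{X\in\fc:\omega(X,\fl)=0\}\ ,\qquad\fy=\{X\in\fc:\omega(X,\fc)=0\}\ .
$$
After passing to such an open subset, these are bundles. If $\fr\ne0$, we apply Proposition \ref{central} and the inductive hypothesis. If $\fr=0$ and $\fy\ne0$, we apply Proposition \ref{kirillov} in the same way.

Suppose that $\fy=0$. Then $\fl=\fc\oplus\fc'$, where $\fc'$ is the $\omega$-orthogonal of $\fc$. It is an ideal, because it contains $[\fl,\fl]$. Its centre is contained in $\fc$, hence is zero, and so $\fc'=0$ by nilpotency. Thus $\fm$ is abelian and symplectic, and Proposition \ref{symplectic} applies. This case includes $\fl=0$.

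Property (P2) for the initial family is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Sufficiency is Lemma \ref{easy}, (ii) and (iii). For necessity, apply Theorem \ref{envelope} to the functions $L^kF$, with $\cC=C^\infty\lan x\ran$ and $\vartheta(g)=g(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{commutators}]
For $a\in\cA$, let $\Lambda(a)\in[0,\infty]$ be the least constant such that
$$
\|[T,\pi(a)]\|\le\Lambda(a)\max_j\|[T,\pi(A_j)]\|
$$
for all $\pi$ and $T$. This seminorm is lower semicontinuous and $*$-invariant, and it satisfies the Leibniz inequality. So $\{a:\Lambda(a)<\infty\}$, with the single norm $\|a\|+\Lambda(a)$, is a differential algebra. It contains the $A_j$, and therefore it contains $\cS(N)^K$ continuously.
\end{proof}

\begin{proof}[Proof of Corollary \ref{propertyS}]
Here the $A_j$ commute. Let $\cC$ be the algebra of functions on $\bR^q$ with bounded derivatives of all orders. It satisfies \eqref{leibniz} by Landau's inequalities. Theorem \ref{envelope}, with $\vartheta(g)=g(A)$, gives for each $F\in\cS(N)^K$ functions $g_k\in\cC$ such that $L^kF=g_k(A)$.

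Bounded spherical functions are of positive type \cite{BJR}. Each of them is thus a coefficient of a unitary representation of $K\ltimes N$ whose $K$-fixed vectors form a line. The action on that line is a character of $\cA$, and it extends $F\mapsto\cG F(\ph)$.

Write $L=\ell(D_1,\dots,D_d)$ with $\ell$ a real polynomial. At $\xi\in\Sigma_\cD$, the character takes on $A_j$ the value $\beta_j(\xi)$, where $\beta_j$ is a real polynomial in $\xi$ and $1/\ell(\xi)$. Since the Riesz transforms are bounded, there are $C,m$ such that, on $\Sigma_\cD$,
$$
\ell(\xi)\ge1\ ,\qquad|\xi|\le C\ell(\xi)^m\ ,\qquad\cG F(\xi)=\ell(\xi)^{-k}g_k(\beta(\xi))\ .
$$
Consider on $\bR^d$ the functions
$$
G_{n,k}(\xi)=\chi\Big(\frac{|\xi|^2}{C^2\ell(\xi)^{2m}}\Big)\,\psi_n(\ell(\xi))\,\ell(\xi)^{-k}g_k(\beta(\xi))\ .
$$
On the support of $G_{n,k}$ we have $\ell\approx2^n$ and $|\xi|=O(2^{nm})$. So its $p$-th Schwartz norm is at most $C_{k,p}2^{n(c_p-k)}$, with $c_p$ independent of $k$.

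If $k(n)$ tends to infinity slowly enough, $\sum_nG_{n,k(n)}$ converges in $\cS(\bR^d)$, and it agrees with $\cG F$ on $\Sigma_\cD$. The continuous injection of Theorem \ref{known} is therefore onto, and it is an isomorphism by the open mapping theorem.
\end{proof}

\end{document}
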